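# Zeeman's conjecture holds with one extra interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $K\times I^2$ is collapsible for every compact contractible two-dimensional polyhedron $K$. We also prove that $X\times I^{\max(n,4)}$ is collapsible for every compact contractible $n$-dimensional polyhedron $X$. This improves Cohen's exponents $6$ and $2n$. For every $n\ne3$ the new exponent is within one of the best possible.

## 1. Introduction

All polyhedra are compact, all maps are piecewise linear, and $I=[0,1]$. A polyhedron $X$ is *$q$-collapsible* if $X\times I^q$ is collapsible. Let $q(n)$ be the least $q$ such that every contractible polyhedron of dimension at most $n$ is $q$-collapsible. The dunce hat shows that $q(2)\ge1$, and Zeeman's conjecture [Z] says that $q(2)=1$.

### Previous results

- Cohen [C] proved that $q(2)\le 6$ and that $q(n)\le 2n$ for $n\ge3$. His bound $q(2)\le5$, obtained assuming the four-dimensional Poincaré conjecture, is quoted in [BL].
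- Berstein, Cohen and Connelly [BCC] proved that $q(n)\ge n-1$ for $n\ge3$. See also [MZ, Remark 1.13].
- Kreher and Metzler [KM] proved that an $n$-polyhedron which $(n+1)$-deforms to a point has a $1$-collapsible $n$-dimensional expansion. This does not bound the exponent of the original polyhedron.
- Dynnikov [D] proved that if all contractible *standard* $2$-polyhedra are $q$-collapsible, then so are all contractible $2$-polyhedra. With the theorems of Gillman–Rolfsen, Matveev and Perelman, this makes Zeeman's conjecture equivalent to the stable Andrews–Curtis conjecture. He raises the question of the value of $q(2)$.

### New results

**Theorem 1.** *If $K$ is a contractible $2$-polyhedron, then $K\times I^2$ is collapsible.*

Thus, for every $q\ge2$, the conclusion of Dynnikov's theorem holds unconditionally.

**Theorem 2.** *If $X$ is a contractible polyhedron of dimension at most $n$, then $X\times I^{\max(n,4)}$ is collapsible.*

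Combining these with [D] and [BCC] gives the following.

**Corollary.** *We have $q(2)=1$ if the stable Andrews–Curtis conjecture is true, and $q(2)=2$ if it is false. Moreover, $2\le q(3)\le4$, and*
$$n-1\le q(n)\le n\qquad\text{for all }n\ge4.$$

We do not decide between the remaining values. In particular, we do not settle Zeeman's conjecture.

Theorem 1 is proved in §§3–4. It uses the results of Dynnikov, Matveev, Gillman–Rolfsen and Perelman stated in §4. Theorem 2 is proved in §§5–6 and uses only classical topology.

## 2. Fibrewise collapsing

An elementary collapse $P_0\cup B\searrow P_0$ removes a ball $B$ that meets $P_0$ in a codimension-zero ball of $\partial B$. The complementary ball in $\partial B$ is the *free face*. We use the following standard facts; see [RS] for background.

- If $P\searrow P_0$ and $Y_0\subset Y$, then $P\times Y\searrow (P_0\times Y)\cup(P\times Y_0)$.
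- If $P\searrow P_0$ and $W\cap P\subset P_0$, then $W\cup P\searrow W\cup P_0$.
- A collapsible polyhedron collapses to each of its points.
- A collapse can be made simplicial in a subdivision of any given triangulation of the pair.

**Lemma 2.1.** *Let $f\colon P\to Y$ be a map of polyhedra.*

*(a) If $P_0\subset P$ is a subpolyhedron and $f^{-1}(y)\searrow f^{-1}(y)\cap P_0$ for all $y$, then $P\searrow P_0$.*

*(b) If all fibres of $f$ are nonempty and collapsible, and $Y\searrow Y_0$, then $P\searrow f^{-1}(Y_0)$. In particular, for such $f$, if $Y$ is $q$-collapsible then so is $P$.*

*Proof.* (a) Make $f$ simplicial, with $P_0$ a subcomplex. Treat the simplices $\sigma$ of $Y$ in order of decreasing dimension. It suffices to show
$$f^{-1}\sigma\searrow f^{-1}(\partial\sigma)\cup(P_0\cap f^{-1}\sigma).$$
Let $\sigma'$ be a smaller concentric copy of $\sigma$, and let $(F,F_0)$ be the fibre of $(P,P_0)$ over its centre. The part of $(P,P_0)$ over $\sigma'$ is isomorphic, as a pair of convex cell complexes, to $\sigma'\times(F,F_0)$. Collapse it to $(\partial\sigma'\times F)\cup(\sigma'\times F_0)$.

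For a proper face $\rho$ of $\sigma$, let $\rho'$ be the corresponding face of $\sigma'$, and let $\hat\rho$ be the convex hull of $\rho\cup\rho'$. For each simplex $\tau\not\subset P_0$ with $f(\tau)=\sigma$, collapse the convex cell $\tau\cap f^{-1}\hat\rho$ through its facet $\tau\cap f^{-1}\rho'$. Taken in order of decreasing dimension, these facets are free. This proves (a).

(b) After subdivision, we may assume that $f$ is simplicial and that $Y\searrow Y_0$ removes one simplex $\sigma$ and its free face. Choose a simplex $\tilde\sigma$ mapped isomorphically onto $\sigma$. By (a), $P\searrow f^{-1}(Y_0)\cup\tilde\sigma$, which collapses to $f^{-1}(Y_0)$. For the last assertion, apply this to $f\times\mathrm{id}_{I^q}$. ∎

**Lemma 2.2 (cancelling one sheet).** *Let $R$ be a $k$-ball and $C$ a ball. Suppose that $R\times C\subset W$ and that $\operatorname{int}R\times C$ is open in $W$. Let $t$ be a $(k+1)$-ball with $t\cap W=\partial t$. Suppose that, within $\operatorname{int}R\times C$, the sphere $\partial t$ coincides with the graph of a map $R\to C$. Then*
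$$W\cup t\searrow W\setminus(\operatorname{int}R\times C).$$

*Proof.* By Lemma 2.1(a), $R\times C$ collapses to the union of $\partial R\times C$ and the graph. The graph is then a free face of $t$. ∎

For a map $H\colon B\to Z$, write $\operatorname{gr}H=\{(H(b),b)\}\subset Z\times B$.

**Lemma 2.3.** *For every map $H\colon D\times I\to Z$ of polyhedra,*
$$Z\times D\times I\searrow (Z\times D\times0)\cup\operatorname{gr}H.$$

*Proof.* By Lemma 2.1(a), applied to the projection to $D$, we may assume that $D$ is a point. Divide $I$ into intervals $[a,b]$ on which $H$ is linear, with image a segment or point $\kappa$.

The slab $Z\times[a,b]$ collapses to $(Z\times a)\cup(\kappa\times[a,b])$. If $\kappa$ is a segment, the rectangle $\kappa\times[a,b]$ collapses to the union of its bottom side and the diagonal $\operatorname{gr}(H|_{[a,b]})$. Perform these collapses from the top slab downwards. ∎

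## 3. A 2-collapsible expansion

The next proposition is in the spirit of [KM]. Its proof uses the two ways of compressing a surface along dual systems of curves, an idea that underlies Quinn's $s$-move [Q].

**Proposition 3.1.** *Let $K_0$ be the polyhedron of a presentation $\langle x_1,\dots,x_m\mid r_1,\dots,r_m\rangle$ of the trivial group. Suppose that each $r_ix_i^{-1}$ lies in the commutator subgroup of the free group. Then there is a $2$-polyhedron $K'$ such that $K'\searrow K_0$ and $K'\times I^2$ is collapsible.*

*Proof.* Let $\Gamma\subset K_0$ be the wedge of the circles $x_l$.

**Step 1. Capped surfaces.** The commutator subgroup is generated by conjugates of commutators of generators. Hence we can write
$$r_i=\Bigl(\prod_k[u_k,v_k]\Bigr)x_i,$$
where each $v_k$ is conjugate to a generator. We suppress the dependence of $u_k,v_k$ on $i$.

Take a closed orientable surface $\Sigma_i$ with one handle for each commutator. Let $a_k,b_k$ be its standard curves: $a_k$ crosses $b_k$ once, and there are no other intersections. Choose disjoint discs $\rho_i,\delta_i\subset\Sigma_i$ away from these curves.

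The displayed equation gives a map $\Sigma_i\setminus\operatorname{int}\delta_i\to K_0$ with these properties:

- on $\rho_i$ it is the characteristic map of the cell $r_i$;
- the rest of the surface maps to $\Gamma$;
- $\partial\delta_i$ maps homeomorphically to $x_i$;
- each $b_k$ maps to a loop freely homotopic in $\Gamma$ to a generator.

Attach discs $\alpha_k,\beta_k$ along $a_k,b_k$, and call the resulting polyhedron $U_i$. Choose a small disc inside each $\beta_k$. These small discs and $\delta_i$ are the *holes* of $U_i$.

Extend the map over each $\beta_k$ minus its open hole, with values in $\Gamma$, so that the boundary of the hole maps homeomorphically to a circle $x_l$. Give that hole the label $l$, and give $\delta_i$ the label $i$. Extend the map over the $\alpha_k$ using $\pi_1K_0=1$.

For each $l$, take a disc $D_l$ with a smaller disc $S_l$ in its interior, and put $s_l=\partial S_l$. Form $\hat A$ from $\bigsqcup U_i$ by identifying all holes labelled $l$ with $D_l$, compatibly with their boundary maps to $x_l$. Put
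$$A=\hat A\setminus\bigcup_l\operatorname{int}S_l.$$
Projecting each annulus $D_l\setminus\operatorname{int}S_l$ to $x_l$, we obtain a map $\varphi\colon A\to K_0$ which takes $s_l$ homeomorphically to $x_l$.

Triangulate so that $\varphi$ is simplicial and all the pieces above are subcomplexes. Choose a triangle $R_i$ inside the open cell $r_i$. Then:

$(*)$ Outside the discs $\alpha_k$, exactly one triangle of $A$ maps onto $R_i$, and it lies in $\rho_i$.

**Step 2. A three-manifold.** Let $a_k^+,b_k^+$ be thin one-sided collars of $a_k,b_k$ in $\Sigma_i$. In $U_i\times[0,3]$, put
$$N_i=(\Sigma_i\times[1,2])\cup\bigcup_k\bigl((\alpha_k\cup a_k^+)\times[2,3]\bigr)\cup\bigcup_k\bigl((\beta_k\cup b_k^+)\times[0,1]\bigr).$$
This is a thickened surface with $2$-handles attached along the $a_k$ above and the $b_k$ below. These curves form the standard Heegaard diagram of $S^3$, so $N_i\cong S^2\times I$. The upper boundary sphere $\partial_+N_i$ lies over $\Sigma_i\cup\bigcup\alpha_k$. The lower one, $\partial_-N_i$, lies over $\Sigma_i\cup\bigcup\beta_k$.

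Over each hole, $N_i$ is the product of that hole with an interval. Change the upper and lower height functions near the holes so that holes with the same label have disjoint intervals in $[0,3]$, and the interval of each $\delta_i$ contains $3$. The $N_i$ now embed disjointly in $\hat A\times[0,3]$. Put
$$M_0=\bigcup_iN_i\cup\bigcup_l(D_l\times[0,3]),\qquad Q=M_0\cap(A\times[0,3]).$$
Both are $3$-manifolds, since they are obtained by gluing $3$-manifolds along disjoint boundary annuli.

The sphere $\partial_+N_i$ meets the cylinders $D_l\times[0,3]$ only in $D_i\times3$. It is therefore a boundary component of $M_0$. Cap it with a $3$-ball $O_i$, for each $i$, and call the result $M$. The sets $E_i=N_i\cup O_i$ are disjoint $3$-balls in $M$, with $\partial E_i=\partial_-N_i$.

The sets $W_i=O_i\cup(S_i\times[0,3])$ are also disjoint $3$-balls. We have $M=Q\cup\bigcup W_i$, and
$$W_i\cap Q=(s_i\times[0,3])\cup\bigl(\partial_+N_i\setminus(\operatorname{int}S_i\times3)\bigr)$$
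is a disc in both boundaries.

So $M\times I$ is obtained from $Q\times I$ by attaching $4$-balls along disjoint boundary $3$-balls whose interiors miss $Q\times0$. Absorb each $4$-ball into a collar of its attaching $3$-ball, pinched along the boundary of that $3$-ball. This gives a homeomorphism
$$M\times I\cong Q\times I\quad\text{which is the identity on }Q\times0.\tag{1}$$

**Step 3. The expansion.** Let $G$ be the $1$-skeleton of $A$. Write each triangle of $A$ as $\sigma=(\partial\sigma\times[0,2])\cup\sigma'$, where $\partial\sigma\times0=\partial\sigma$ and $\sigma'$ is a smaller disc. Put $A^-=A\setminus\bigcup\operatorname{int}\sigma'$.

Let $\operatorname{Cyl}(\varphi|_G)$ be the polyhedral mapping cylinder. It has a square for each edge of $G$ mapped onto an edge, and a triangle for each edge mapped to a vertex. Glue its two ends to $K_0$ and $A^-$:
$$K'=K_0\cup\operatorname{Cyl}(\varphi|_G)\cup A^-.$$
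Then $\dim K'=2$. Since $A^-\searrow G$, we have $K'\searrow K_0$.

For each triangle $\sigma$, the set
$$\Delta_\sigma=\operatorname{Cyl}(\varphi|_{\partial\sigma})\cup\varphi(\sigma)$$
is an embedded disc in $K'$ with boundary $\partial\sigma$. If $\varphi(\sigma)$ is a triangle, it is a prism boundary without its lid. If $\varphi(\sigma)$ is an edge, it consists of two squares and a triangle. If $\varphi(\sigma)$ is a vertex, it is a cone.

Choose distinct positive multiples $h_\sigma$ of $4$, and let $L=3+\max h_\sigma$. We construct an embedding
$$j\colon A\times[0,3]\to P:=K'\times[0,L].$$
For $h=h_\sigma$, take a homeomorphism $\theta_\sigma$ from $[0,2]\times[0,3]$ onto the U-shaped disc
$$([0,2]\times[0,3])\cup([1,2]\times[0,h+3])\cup([0,2]\times[h,h+3])$$
with $\theta_\sigma(0,z)=(0,z)$ and $\theta_\sigma(2,z)=(0,h+3-z)$. Take a homeomorphism $\psi_\sigma\colon\sigma'\to\Delta_\sigma$ with $\psi_\sigma(w,2)=w$ for $w\in\partial\sigma$. Define
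$$j=\mathrm{id}_{\partial\sigma}\times\theta_\sigma\ \text{ on }\partial\sigma\times[0,2]\times[0,3],\qquad j(y,z)=(\psi_\sigma(y),\,h_\sigma+3-z)\ \text{ for }y\in\sigma'.$$

These formulas agree on overlaps, and $j$ is the identity on $G\times[0,3]$. Different triangles have disjoint open collars and disjoint intervals $[h_\sigma,h_\sigma+3]$, so $j$ is injective. Use $j$ to regard $Q$ as a subset of $P$.

**Step 4. The collapse.** Using (1), we have
$$K'\times I^2\cong P\times I\ \searrow\ (P\times0)\cup(Q\times I)\ \cong\ P\cup_{Q=Q\times0}(M\times I).$$
Collapse $M\times I$ to $(M\times0)\cup\bigcup(E_i\times I)$. Then collapse each $4$-ball $E_i\times I$ through its free face $O_i\times0$. What remains is
$$P\cup\bigcup_l(S_l\times[0,3])\cup\bigcup_it_i,\qquad t_i=(\partial E_i\times I)\cup(E_i\times1).$$
Each $t_i$ is a $3$-ball which meets the rest exactly in its boundary $\partial_-N_i$.

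These boundary spheres have no points over the open discs $\alpha_k$. Over $\rho_i$ they consist of the single disc $\rho_i\times1$. By $(*)$ and the formula for $j$, the set $\operatorname{int}R_i\times[0,L]$ therefore meets only the sphere $\partial t_i$, and meets it in one horizontal sheet.

Apply Lemma 2.2 for each $i$. With $K''=K'\setminus\bigcup\operatorname{int}R_i$, we are left with
$$(K''\times[0,L])\cup\bigcup_l(S_l\times[0,3])\ \searrow\ K''\cup\bigcup_lS_l.$$
Now collapse $A^-$ to $G$. Collapse the mapping cylinder to its base together with the cylinders on the circles $s_l$. Finally, collapse $K_0\setminus\bigcup\operatorname{int}R_i$ to $\Gamma$. This leaves $\Gamma$ with one disc attached homeomorphically along each circle $x_l$. That is a wedge of discs, so it is collapsible. ∎

## 4. Proof of Theorem 1

A finite $2$-dimensional cell complex, not necessarily regular, is *standard* if its edges all have degree three and its vertex links are all homeomorphic to the complete graph $\mathscr K_4$. A *$3$-deformation* is a sequence of collapses and expansions through polyhedra of dimension at most three.

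For $2$-polyhedra, the following operations are realised by $3$-deformations: contracting a collapsible subpolyhedron, homotoping attaching maps of $2$-cells, and Andrews–Curtis moves. See [D, Lemma 4.5] and [HMS, Chapter I].

We use three known results.

**(A)** If all contractible standard $2$-polyhedra are $2$-collapsible, then so are all contractible $2$-polyhedra [D, Theorem 1.4].

**(B)** A contractible standard $2$-polyhedron which embeds in a $3$-manifold is $1$-collapsible. This is [GR] together with the Poincaré conjecture, proved by Perelman [MT].

**(C)** Let $K$ and $K^*$ be standard $2$-polyhedra which are $3$-deformable to each other. Suppose that $K$ embeds in no $3$-manifold. If $K^*$ is $2$-collapsible, then so is $K$.

Statement (C) combines two results. Matveev [M] proves that $K$ can be transformed into $K^*$ by his moves $T_1^{\pm1},T_2^{\pm1},T_3^{-1}$; see [D, §4.3] for this formulation. Dynnikov shows that $q$-collapsibility of the result of any such move implies $q$-collapsibility of the original polyhedron, for every $q\ge1$ [D, Lemmas 4.4, 4.9 and 4.11].

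The polyhedron $K'$ of Proposition 3.1 is not standard. We therefore need a standardisation which transfers collapsibility in the direction opposite to Dynnikov's.

**Lemma 4.1.** *Every $2$-collapsible $2$-polyhedron $K'$ is $3$-deformable to a $2$-collapsible standard polyhedron.*

*Proof.* We begin with an observation. For a simplicial complex $G$, order the vertices and give $G\times I$ the corresponding product triangulation. Map it simplicially to the cone on $G$, sending $G\times1$ to the apex. Over a point interior to the cone on a simplex $\rho$, the fibre is a cone whose apex corresponds to the last vertex of $\rho$. Over the base, the fibres are points.

Consequently, suppose that a collapsible subpolyhedron $V$ has an outer collar on its frontier. Then contracting $V$ to a point is realised by a PL map with collapsible fibres, one of which is $V$.

**Step 1. Connect the links.** Triangulate $K'$ and attach a new triangle along each edge. Whenever a vertex link is disconnected, attach a triangle along two edges representing different components of that link; its third edge is new. These operations are expansions. They give a $2$-collapsible regular complex $K_1$ in which every vertex has connected link and lies on at least two edges.

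**Step 2. Make all edge degrees at least three.** Let $B$ be Bing's house with two rooms, a standard spine of the $3$-ball. By (B), $B\times I$ is collapsible.

Choose a point $b$ inside a triple edge of $B$. The point $(b,1/2)$ has a small cone neighbourhood $V=\text{tripod}\times e\times J$, where $e$ is an arc of that edge and $J\subset I$ is an interval. Contracting $V$ gives a copy of $B\times I$, which collapses to the image of $V$. The observation and Lemma 2.1(b) yield
$$B\times I\searrow V\searrow e\times J.$$

For each edge $e_k$ of $K_1$, $1\le k\le s$, attach a copy $B_k$ of $B$ by identifying $e$ with $e_k$. Call the result $K_2$. By rescaling, choose intervals $I=I_1\supset\dots\supset I_{s+1}$ with $B_k\times I_k\searrow e_k\times I_{k+1}$. Put
$$P_k=(K_1\times I_{s+1})\cup\bigcup_{l\ge k}(B_l\times I_l).$$
Lemma 2.1(a) gives $K_2\times I\searrow P_1$. Since $(B_k\times I_k)\cap P_{k+1}\subset e_k\times I_{k+1}$, we also have
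$$P_k\searrow P_{k+1}\cup(e_k\times I_{k+1})\searrow P_{k+1},$$
where the second collapse is again fibrewise. Thus $K_2\times I\searrow K_1\times I_{s+1}$. It follows that $K_2$ is $2$-collapsible and $3$-deformable to $K_1$.

All edges of $K_2$ have degree at least three. Each vertex link is either $\mathscr K_4$, or a link of $K_1$ with a theta graph attached at every vertex. So all vertex links are connected and have first Betti number at least three.

**Step 3. Resolve the edges.** Away from the vertex cones, a neighbourhood of an edge of degree $d$ is the product of an interval and a star with $d$ leaves. Replace the star by a trivalent tree with the same leaves. Each vertex link becomes a connected trivalent graph $G_v$ with unchanged Betti number. Cone off these graphs to obtain $K_3$.

Contracting the inner edges of the trees, and extending conically, gives a map $K_3\to K_2$ whose fibres are points or trees. By Lemma 2.1(b), $K_3$ is $2$-collapsible.

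The preimage of the $1$-skeleton of $K_2$ is that graph with each edge replaced by the suspension of a tree. It collapses to a copy of the graph, and within it the attaching maps of the old $2$-cells are homotopic to their original attaching maps. So $K_3$ is $3$-deformable to $K_2$.

**Step 4. Resolve the vertices.** A *flip* of a trivalent graph shrinks a non-loop edge and re-expands the resulting four-valent vertex in a different way. Loops and multiple edges are allowed. Any two connected trivalent graphs with the same Betti number are related by flips. Indeed, cutting the edges outside a maximal tree reduces this to the familiar statement for trivalent trees with the same labelled leaves.

We can therefore change $G_v$ by flips into a graph obtained from $\mathscr K_4$ by repeatedly replacing a vertex with a triangle. Then shrink these triangles, one at a time, to reach $\mathscr K_4$. Let $V_v$ be the $2$-polyhedron traced out by this sequence of graphs, capped with the cone on $\mathscr K_4$.

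Each flip and each shrinking contributes one vertex with link $\mathscr K_4$. Each graph vertex traces a triple line, which ends at such a vertex or at the final apex. Each graph edge traces a disc, and this disc meets $G_v$ in at most one edge.

The polyhedron $V_v$ is collapsible, because each stage collapses onto its outgoing graph. The stages that shrink an edge or triangle are mapping cylinders. A stage that creates an edge collapses first to the outgoing graph together with the triangle traced by that edge, and then to the outgoing graph.

Replace the cone on each $G_v$ by $V_v$. By the description above, the resulting polyhedron $K^*$ is standard. Contracting the $V_v$ recovers $K_3$. So $K^*$ is $3$-deformable to $K_3$, and it is $2$-collapsible by the observation and Lemma 2.1(b). ∎

*Proof of Theorem 1.* By (A) and (B), we may assume that $K$ is standard and embeds in no $3$-manifold.

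Contracting a maximal tree gives a balanced presentation of the trivial group. Its exponent-sum matrix is invertible over $\mathbb Z$. Andrews–Curtis moves realise the row operations that reduce this matrix to the identity. So $K$ is $3$-deformable to a polyhedron $K_0$ as in Proposition 3.1.

By that proposition and Lemma 4.1, $K$ is $3$-deformable to a $2$-collapsible standard polyhedron. Now apply (C). ∎

## 5. Lowering the dimension

The next lemma pairs the top-dimensional cells, homologically, with cells one dimension lower. All the cells lie inside the given polyhedron.

**Lemma 5.1.** *Let $X$ be an acyclic polyhedron of dimension at most $n$, where $n\ge3$. Then, for some $p\ge0$, there are collapses*
$$X\searrow Z\cup e_1\cup\dots\cup e_p,\qquad Z\searrow Y=X'\cup f_1\cup\dots\cup f_p$$
*with the following properties.*

1. *The $e_j$ are $n$-balls with disjoint interiors, and $e_j\cap Z=\partial e_j$.*
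2. *The $f_j\subset\partial e_j$ are disjoint $(n-1)$-balls, and $f_j\cap X'=\partial f_j$.*
3. *With the boundary orientations, $[\partial e_j]=[f_j]$ in $H_{n-1}(Z,X')$.*
4. *$X'$ is acyclic and has dimension at most $n-1$.*

*Proof.* Triangulate $X$ and collapse until no $n$-simplex has a free face. Orient the simplices. Let $\varepsilon_\sigma$ be the basis of $\mathbb Z^p$ indexed by the remaining $n$-simplices.

**An integer computation.** We consider *variables* $y$, each having a *type*, which is an $n$-simplex, and a *value* $v(y)\in\mathbb Z^p$. Initially there is one variable $x_\sigma$ of each type $\sigma$, with value $\varepsilon_\sigma$.

A *step* is the following operation. Choose an $(n-1)$-simplex $\tau$, and list all its $n$-dimensional cofaces as $\sigma_0,\dots,\sigma_d$, with incidence signs $\eta_0,\dots,\eta_d$. Choose existing variables $y_1,\dots,y_d$ of types $\sigma_1,\dots,\sigma_d$. Create a new variable $y_0$ of type $\sigma_0$, with value determined by
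$$\sum_{k=0}^d\eta_kv(y_k)=0.\tag{2}$$

Let $V_\sigma$ be the set of values of type $\sigma$ obtainable in finitely many steps. We claim that $0\in V_\sigma$.

For $\tau$ as above, take any $w\in\sum_{k\ge2}\eta_kV_{\sigma_k}$, with $w=0$ if $d=1$. Solving (2) for $y_0$ and for $y_1$ gives the two inclusions in
$$-\eta_0V_{\sigma_0}=\eta_1V_{\sigma_1}+w.\tag{3}$$
Consider one class of $n$-simplices under the equivalence relation generated by sharing an $(n-1)$-face. By (3), the difference set $V_\sigma-V_\sigma$ and the group
$$\Lambda=\{u\in\mathbb Z^p:V_\sigma+u=V_\sigma\}$$
are the same for all $\sigma$ in the class.

Some face in the class has at least three cofaces. Otherwise the sum of the simplices in the class would be a nonzero $n$-cycle modulo $2$. Varying $w$ in (3) at this face gives $V_\sigma-V_\sigma\subset\Lambda$. Hence $V_\sigma=\varepsilon_\sigma+\Lambda$ throughout the class.

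Equation (2) now shows that $\sum_k\eta_k\varepsilon_{\sigma_k}\in\Lambda$ for every face $\tau$ in the class. These vectors are the coboundaries of the faces. Since $H^n(X;\mathbb Z)=0$, their span contains every $\varepsilon_\sigma$ in the class. So $\varepsilon_\sigma\in\Lambda$, which proves the claim.

Fix a finite sequence of steps which produces a variable $z_\sigma$ of type $\sigma$ and value $0$ for every $\sigma$.

**Geometric realisation.** For each step $g$, choose a small $(n-1)$-ball $d_g$ inside its face $\tau$, with all these balls disjoint. For each variable $y$ of type $\sigma$, choose an $n$-ball $B_y\subset\sigma$ such that:

- $B_y\cap\partial\sigma$ is the union of the $d_g$ for the steps in which $y$ is created or used;
- balls of the same type are disjoint, except that $B_{x_\sigma}$ and $B_{z_\sigma}$ meet in a common boundary $(n-1)$-ball $f_\sigma\subset\operatorname{int}\sigma$.

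To construct these balls, choose disjoint trees in $\sigma$ joining the required boundary points. Join the trees of $x_\sigma$ and $z_\sigma$ by one more arc. General position allows this because $n\ge3$. Take regular neighbourhoods, and cut across the extra arc to obtain $f_\sigma$.

Put $e_\sigma=B_{x_\sigma}$ and $Z=X\setminus\bigcup\operatorname{int}e_\sigma$. Go through the steps in order. When step $g$ creates $y$, the interiors of all other balls adjacent to $d_g$ have already been removed. So we can collapse $B_y$ through $d_g$. This gives
$$Z\searrow X''\cup\bigcup f_\sigma,$$
where $X''$ is $X$ minus the interiors of all the $B_y$, $d_g$ and $f_\sigma$.

In each $\sigma$, the closure of the complement of the balls is a connected $n$-manifold, with free faces along the balls. Triangulate it and remove all its $n$-simplices by collapses along a spanning tree of its dual graph. These collapses leave the spheres $\partial f_\sigma$ intact. They reduce $X''$ to a polyhedron $X'$ of dimension at most $n-1$. Properties 1 and 2 hold.

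Orient each $B_y$ by its type, and consider the chain
$$c_\sigma=\sum_yv(y)_\sigma B_y,$$
where $v(y)_\sigma$ is the $\sigma$-coordinate of $v(y)$. This chain is $e_\sigma$ plus a chain in $Z$. By (2), every $d_g$ has coefficient zero in $\partial c_\sigma$. The coefficient of $f_{\sigma'}$ is
$$v(x_{\sigma'})_\sigma-v(z_{\sigma'})_\sigma=\delta_{\sigma\sigma'}.$$
So $[\partial e_\sigma]=[f_\sigma]$ in $H_{n-1}(Z,X'')\cong H_{n-1}(Z,X')$. This is property 3.

Finally, $H_*(X,Z)$ is free on the $e_\sigma$, and $H_*(Z,X')$ is free on the $f_\sigma$. The boundary map between them is an isomorphism. Hence $H_*(X,X')=0$, which gives property 4. ∎

**Proposition 5.2.** *Let $X$ be contractible of dimension at most $n$, where $n\ge4$. Then $X\times I^n$ collapses to a copy of $X'\times I^n$ for some contractible polyhedron $X'$ of dimension at most $n-1$.*

*Proof.* Apply Lemma 5.1. We may assume that $X=Z\cup\bigcup e_j$. The cells $f_j$ and $e_j$ have dimension at least three, so $X'$ is simply connected and hence contractible. Therefore $Z$ has the homotopy type of a wedge of $(n-1)$-spheres, and
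$$\pi_{n-1}(Z)\cong H_{n-1}(Z,X').$$

Represent the cube as the $n$-ball $C=B_0\cup B_1\cup\dots\cup B_p$, where
$$B_0=I^{n-1}\times[-1,0],\qquad B_j=D_j\times[0,1],$$
and the $D_j$ are disjoint $(n-1)$-cubes inside $I^{n-1}$. Choose homeomorphisms $h_j\colon B_j\to e_j$ taking the base $D_j\times0$ onto $f_j$.

Define $H_j\colon\partial B_j\to Z$ to equal $h_j$ outside the interior of the base. Extend it over the base with values in the contractible space $X'$. Its class in $H_{n-1}(Z,X')$ is $[\partial e_j]-[f_j]=0$. So it extends to a map $H_j\colon B_j\to Z$.

Lemmas 2.1(a) and 2.3 give
$$X\times C\ \searrow\ (Z\times C)\cup\bigcup_j\operatorname{gr}h_j\ \searrow\ (Z\times B_0)\cup\bigcup_jt_j,$$
where $t_j=\operatorname{gr}h_j\cup\operatorname{gr}H_j$. The second collapse is allowed because $\operatorname{gr}h_j$ meets $Z\times C$ only within $(Z\times B_0)\cup\operatorname{gr}H_j$.

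The two graphs in $t_j$ meet exactly over $\partial B_j$ minus the open base. So $t_j$ is an $n$-ball. Its boundary consists of the two graphs over the base. One of them projects homeomorphically onto $f_j$, and the other lies in $X'\times B_0$.

Collapse $Z\times B_0$ to $Y\times B_0$, and apply Lemma 2.2 to each pair $f_j,t_j$. What remains is $X'\times B_0$. ∎

## 6. Dimension three, and the proof of Theorem 2

For $n=3$, the polyhedron $X'$ of Lemma 5.1 need not be simply connected. We handle this by inserting cancelling pairs of four-dimensional handles.

**Proposition 6.1.** *If $X$ is contractible of dimension at most three, then $X\times I^4$ is collapsible.*

*Proof.* Apply Lemma 5.1 with $n=3$, and assume that $X=Z\cup\bigcup e_j$. Both $Z$ and $Y$ are simply connected.

Triangulate $X'$ with the circles $\partial f_j$ in its $1$-skeleton $\Gamma$. Choose a maximal tree $T\subset\Gamma$. Let $x_1,\dots,x_m$ be the remaining edges, and let $\xi_l$ be the circle in $T\cup x_l$. Since $X'$ is acyclic, it has exactly $m$ triangles $R_i$, and
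$$\partial R_i=\sum_la_{il}\xi_l\qquad\text{with }(a_{il})\in GL_m(\mathbb Z).$$

Put $c_i=R_i$ for $i\le m$. Let $c_{m+j}$ be the cellular $2$-cycle of $Y$ homologous in $Z$ to $\partial e_j$. By Lemma 5.1(3), it is $f_j$ plus a combination of the $R_i$. Set $a_{il}=0$ for $i>m$.

Write each $c_i$ as a list of oriented cells, with repetitions but no cancelling terms. Let $u_i\in\pi_1\Gamma$ be the product of their boundary loops, based using $T$. As a word in the $x_l$, it has exponent sums $a_{il}$.

**Step 1. Handles.** Let $Q$ be $I^3$ minus the interiors of $p$ disjoint interior $3$-balls $O_j$. Insert $m$ cancelling pairs of $2$- and $3$-handles in the product cobordism $Q\times I$. Relative to its bottom and sides, this writes it as
$$(Q\times[0,1])\cup(\text{2-handles})\cup(Q^+\times[1,2])\cup(\text{3-handles}).\tag{4}$$
Here $Q^+$ is the connected sum of $Q$ with $m$ copies of $S^1\times S^2$.

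Let $V_l\cong S^1\times D^2\subset\operatorname{int}Q$ be the attaching solid tori of the $2$-handles. Let $\Sigma_1,\dots,\Sigma_m\subset Q^+$ be the attaching spheres of the $3$-handles. Their intersection matrix with the belt circles of the $2$-handles is initially the identity.

Whenever this matrix is invertible over $\mathbb Z$, the complement of the spheres is connected, since otherwise its rows would be dependent modulo $2$. So any $3$-handle can be slid over any other, with either sign. By slides and changes of orientation, make the matrix equal to $(a_{il})_{i,l\le m}$.

Add spheres $\Sigma_{m+j}$ parallel to $\partial O_j$. Let $N_j\cong S^2\times I$ be the region between $\Sigma_{m+j}$ and $\partial O_j$.

By finger moves, isotope the whole system of spheres to create as many extra pairs of opposite intersections with the belt circles as we wish. We may thus assume that the signed intersections of each $\Sigma_i$, listed in some order, spell the word $u_i$ followed by pairs $x_lx_l^{-1}$.

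We may also assume that the spheres meet the $2$-handles in discs $D^2\times\mathrm{pt}$. Removing the interiors of these discs from $\Sigma_i$ leaves a planar surface $P_i\subset Q$. Put
$$U=\bigcup_lV_l\cup\bigcup_iP_i.$$
Every component of $Q\setminus U$ meets $\partial Q$. Indeed, this holds for $Q^+\setminus\bigcup\Sigma_i$, and removing thin neighbourhoods of arcs and circles does not disconnect a $3$-manifold.

**Step 2. A map $g\colon I^3\to X$.** On $V_l$, let $g$ be the projection to $S^1$ followed by a homeomorphism onto $\xi_l$. Use orientations for which the boundary circles of $P_i$ read the letters listed above.

In $P_i$, choose disjoint interior discs and map them homeomorphically onto the cells in the list for $c_i$. The product of the boundary loops of these cells is $u_i$, as is the product of the letters on $\partial P_i$. So $g$ extends over the rest of the planar surface $P_i$ with values in $\Gamma$.

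Since $Y$ is simply connected, the only obstruction to extending $g\colon U\to Y$ over $Q$ lies in
$$H^3(Q,U;\pi_2Y)\cong H_0(Q\setminus U,\partial Q;\pi_2Y)=0.$$
Choose such an extension.

The part of $N_j$ outside the $2$-handles is a homology between $\partial O_j$ and $P_{m+j}$ modulo $\bigcup V_l$. Hence $g_*[\partial O_j]=\pm c_{m+j}$ in $H_2(Y,\Gamma)$, and therefore in $H_2(Y)$. By the Hurewicz theorem, $g|_{\partial O_j}$ is homotopic in $Z$ to a homeomorphism onto $\partial e_j$.

Make this change in a collar disjoint from $U$, and extend $g$ by a homeomorphism $O_j\to e_j$. We now have $g(Q)\subset Z$ and $g(U)\subset Y$. Identify $I^3$ and its subsets with their graphs in $X\times I^3$.

**Step 3. The collapse.** By Lemma 2.1(a) and a product collapse,
$$X\times I^3\times I\ \searrow\ (Z\times I^3\times I)\cup\bigcup_j(O_j\times1)\ \searrow\ (Z\times I^3\times0)\cup(Q\times I)\cup\bigcup_j(O_j\times1).$$
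Use the description (4) of $Q\times I$, in which $O_j$ is attached along $\partial O_j\times2$. Perform the following collapses in order.

1. Collapse each $3$-handle to its core and attaching region.
2. Collapse $Q^+\times[1,2]$ to its bottom together with the cylinders on the $\Sigma_i$, $i\le m$, and on the $N_j$.
3. View $N_j\times[1,2]$ as $S^2$ times a square. Collapse it from the free side $\partial O_j\times[1,2]$ onto the other three sides.
4. Collapse $Q\times[0,1]$ to $(Q\times0)\cup(U\times[0,1])$.
5. Collapse $Z\times I^3$ to $Y\times I^3$.

Absorb each $V_l\times[0,1]$ into its $2$-handle. What remains is $Y\times I^3$, with $2$-handles attached along the $V_l$, and with disjoint $3$-balls $t_1,\dots,t_{m+p}$ attached along their entire boundaries. The ball $t_i$ is the union of $P_i\times[0,1]$, $\Sigma_i\times[1,2]$ and a cap. The cap is the core of a $3$-handle if $i\le m$, and is $(N_j\times2)\cup O_j$ if $i=m+j$. In either case, $t_i\cap(Y\times I^3)=P_i$.

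Over $\operatorname{int}f_j$, only $t_{m+j}$ is attached, and it has exactly one sheet there. Cancel all these pairs by Lemma 2.2. After that, only $t_i$ is attached over $\operatorname{int}R_i$, again with exactly one sheet. Cancel these pairs too.

We are left with $\Gamma\times I^3$ and the $2$-handles. Collapse each handle to its core and attaching region. The boundary of the $l$-th core projects homeomorphically onto $\xi_l$. So exactly one core passes over the open edge $x_l$, and it passes once. Applying Lemma 2.2 for each $l$ leaves $T\times I^3$, which is collapsible. ∎

*Proof of Theorem 2.* For $n\le3$, this is Proposition 6.1. For $n\ge4$, Proposition 5.2 collapses $X\times I^n$ to a copy of $X'\times I^n$, with $X'$ contractible of dimension at most $n-1$. Since $n\ge\max(n-1,4)$, this product is collapsible by induction. ∎
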